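# Joint Diagonalization of Hermitian Matrices within a Dimension-Free Factor of the Optimum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how close a polynomial-time algorithm can get to the global optimum when jointly diagonalizing $d$ Hermitian $n\times n$ matrices. We give a randomized algorithm whose off-diagonal error, in the Frobenius norm, exceeds the smallest possible error by a factor that depends only on $d$. No assumption is made on eigenvalue gaps or on the size of the noise. In particular, the nearest normal matrix can be approximated within an absolute constant factor. The algorithm solves a semidefinite relaxation and rounds it one length scale at a time. Over the complex numbers the rounding meets an obstruction of Chern type, which we bound in terms of the unknown optimal solution.

## 1 Introduction

Let $A=(A_1,\dots,A_d)$ be a family of Hermitian matrices in $\mathbb F^{n\times n}$, where $\mathbb F$ is $\mathbb C$ or $\mathbb R$. Joint diagonalization (JD) asks for a unitary $U\in\mathbb F^{n\times n}$ that minimizes
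$$\operatorname{err}(U)=\Big(\sum_{k=1}^d\|\operatorname{offdiag}(U^*A_kU)\|_F^2\Big)^{1/2}.$$
The minimum, denoted by $\epsilon$ throughout, is the distance from $A$ to the commuting Hermitian families. The problem arises in blind source separation and in the estimation of latent variable models, where $\epsilon$ measures noise. For $d=2$ and $\mathbb F=\mathbb C$, it is the classical problem of finding a normal matrix nearest to $A_1+\mathrm iA_2$ [11, 19, 20].

Earlier work falls into three groups.

- *Local optimization* includes Jacobi methods [3, 4, 20] and vector-wise Newton methods [14]. Their convergence theory does not bound the ratio of the error to $\epsilon$ for general input.
- *Methods based on eigenvalue solvers* come with robustness guarantees. He and Kressner [9] showed that diagonalizing a random linear combination gives error $O(n^{3.5}d\,\epsilon)$ with constant probability. They treated normal matrices in [10]. Sutton [22] gave a robust deterministic method for pairs.
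- *Results on almost commuting matrices* bound the distance to commuting matrices by a fractional power of the commutator, in the spectral norm [12] or the normalized Frobenius norm [1, 8]. These bounds are independent of $n$, but they do not yield an error proportional to $\epsilon$.

In this paper, we remove the dependence on $n$ from robust recovery. Our main result (Theorem 8) is an algorithm that, for any input and any tolerance $\delta>0$, achieves
$$\big(\mathbb E\operatorname{err}(U)^2\big)^{1/2}\le C_d\,(\epsilon+\delta).$$
For fixed $d$, its cost is polynomial in $n$ and $\log(2+\|A\|_F/\delta)$. We can take $C_d=\exp((2d)^C)$ with an absolute constant $C$, and $C_d=(2d)^C$ for real input. Corollary 9 gives a constant-factor approximation of the nearest normal matrix. To our knowledge, no polynomial-time algorithm for that problem was known to have a ratio independent of $n$.

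Section 2 presents the algorithm and its relaxation. Section 3 analyzes the rounding and proves the main result.

### 1.1 Frames vs. bases

If the orthonormal basis is replaced by a tight frame, JD becomes a convex problem. The difficulty is to turn a frame of approximate common eigenvectors into a basis. A dimension-free orthogonalization of almost orthogonal measurements was given by de la Salle [21]. Here the cost is a squared distance between eigenvalue vectors, so errors occur at many length scales and must not accumulate.

This resembles the construction of localized Wannier bases, which nonzero Chern numbers obstruct [17]. Conversely, a well-localized basis forces the Chern number to vanish [16]. Lemma 6 is a quantitative statement of the latter kind, for a trace similar to Kitaev's real-space formula [13]. We call this trace the *flux*. The main new step, Lemma 4, shows that small flux allows one to improve the threshold rounding of Connes [6] by a power. This power makes the sum over scales converge. Cutting by nearly invariant projectors is an idea of Davidson [7].

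### 1.2 Labels, tails and frames

From now on, $\|\cdot\|$ is the Frobenius norm, $\|\cdot\|_2$ the spectral norm, $\|\cdot\|_*$ the nuclear norm, and $|\cdot|$ the Euclidean norm. A tuple of matrices is normed as a block column. Products, adjoints and commutators act on tuples componentwise, and $\Phi\cdot B=\sum_k\Phi_kB_k$. Projectors are orthogonal, and $\operatorname{off}(Q)=\|\operatorname{offdiag}Q\|^2$.

The letter $C$ denotes absolute constants. The symbols $\lesssim$ and $\lesssim_d$ hide factors $C$ and $(2d)^C$, respectively.

A *labeled space* is a space $\mathbb F^\Omega$ in which each of the finitely many *sites* $\omega\in\Omega$ has a label $x_\omega\in\mathbb R^d$. Labels may repeat. A function $f$ on $\mathbb R^d$ acts on every labeled space as a diagonal matrix, or as a tuple of diagonal matrices if it is vector-valued. We write $X$ for the function $x\mapsto x$.

For a matrix $V$ between labeled spaces, put $[f,V]=fV-Vf$. The *length* $\ell_{ab}$ of the entry $V_{ab}$ is the $\ell^\infty$ distance between its two labels. The *bandwidth* of $V$ is the largest length of a nonzero entry. Define
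$$T(V;s)=\sum_{\ell_{ab}>s}|V_{ab}|^2,\qquad \mu(V;s)=\sum_{a,b}\min(1,\ell_{ab}/s)^{5/2}|V_{ab}|^2 .$$
Then $T\le\mu$ and $\mu(V;s)=\frac52\int_0^1u^{3/2}\,T(V;us)\,du$.

A *frame* is an isometry $J$ from $\mathbb F^n$ into a labeled space. Its *residual* is $\operatorname{res}(J)=\|XJ-JA\|$. For two frames,
$$\|[X,J'J^*]\|\le\operatorname{res}(J)+\operatorname{res}(J'),\qquad \operatorname{res}(J')\le\operatorname{res}(J)+\|[X,J'J^*]\|.\tag{1.1}$$
If $J$ is unitary, then $\operatorname{err}(J^*)\le\operatorname{res}(J)$. An optimal diagonalizer, labeled by the resulting diagonal entries, gives a unitary frame $J_\star$ with residual $\epsilon$. It is used only in the analysis.

A *labeled basis* of a projector $Q$ is an isometry $U$, defined on a labeled space, with $UU^*=Q$.

## 2 The relax-and-round algorithm

### 2.1 The algorithm

We count operations in exact arithmetic. Elementary functions, Hermitian eigendecompositions, and uniform and Gaussian samples are available as primitives. The constant $K$ below depends only on $d$ and $\mathbb F$, and is fixed in Section 3.5.

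**Algorithm 1.** *Input:* a Hermitian family $A$ and $\delta>0$. *Output:* a unitary matrix.

1. Compute a frame $J$ by Lemma 1. Put $P=JJ^*$ and $\varrho=\operatorname{res}(J)+\delta$.
2. Put $s_0=\varrho/\sqrt n$ and $J_0=I_n$. Give every row of $J_0$ one of the labels of $J$.
3. For $j=0,1,\dots$, while $s_j$ is less than the $\ell^\infty$ diameter of the labels of $J$:
   - Compute $W$ by Lemma 2(d) with $V=J_jJ^*$ and $s=s_j$.
   - Compute a labeled basis $U$ of $WPW^*$ by Theorem 7, with $100ds_j$ as the unit of length.
   - Put $J_{j+1}=U^*WJ$ and $s_{j+1}=100dKs_j$.
4. Return $J_L^*$, where $J_L$ is the last iterate.

Every $J_j$ is unitary, and its labels are among those of $J$.

### 2.2 Correctness of the relaxation

**Lemma 1.** *One can compute a frame $J$ with at most $n^2+1$ rows, with labels in $\prod_k\operatorname{spec}(A_k)$, and with $\operatorname{res}(J)\le3d\epsilon+\delta$. The cost is polynomial in $n$, $d$ and $\log(2+\|A\|/\delta)$.*

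*Proof.* For a finite set $\mathcal X\subset\mathbb R^k$, consider the semidefinite program
$$\min\sum_{x\in\mathcal X}\sum_{l\le k}\operatorname{tr}\big(M_x(A_l-x_lI)^2\big),\qquad M_x\succeq0,\quad\sum_xM_x=I .$$
Splitting each $M_x$ into rank-one terms gives a frame for $A_1,\dots,A_k$ whose squared residual is the objective value. Carathéodory reduction leaves at most $n^2+1$ rescaled terms with the same sum and objective value. The feasible set is bounded and has the analytic center $M_x=I/|\mathcal X|$. An interior-point method therefore solves the program at a cost polynomial in its size and in the logarithm of the accuracy [18].

Let $e_k(\mathcal X)^2$ be the sum of the squared distances to $\mathcal X$ from the labels of $J_\star$, truncated to $k$ coordinates. Moving these labels into $\mathcal X$ shows that the optimum is at most $(\epsilon+e_k(\mathcal X))^2$.

Suppose we have a frame $J$ for the first $k$ matrices, with residual $\varrho_k$ and label set $\mathcal Y$. The columns of $JJ_\star^*$ are unit vectors, so (1.1) gives $e_k(\mathcal Y)\le\varrho_k+\epsilon$. By the Hoffman–Wielandt inequality, $\mathcal X=\mathcal Y\times\operatorname{spec}(A_{k+1})$ satisfies $e_{k+1}(\mathcal X)\le\varrho_k+2\epsilon$. Solving the program on $\mathcal X$ gives $\varrho_{k+1}\le\varrho_k+3\epsilon+\delta/d$. Start with $\varrho_0=0$. ∎

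## 3 Analysis of the rounding

### 3.1 Preliminary results

We use three elementary facts.

- **(F1)** If $M$ is Hermitian, then $\|[B,f(M)]\|\le\operatorname{Lip}(f)\|[B,M]\|$. This holds entrywise in an eigenbasis of $M$.
- **(F2)** Let $\Pi$ be a projector of rank $m$, and let $U'$ have $m$ orthonormal columns. The polar decomposition of $\Pi U'$ gives an orthonormal basis $U$ of the range of $\Pi$ with $\|U-U'\|^2\le2\|(I-\Pi)U'\|^2$.
- **(F3)** If $0\preceq M\preceq I$ has integer trace $m$, its $m$ largest eigenvalues sum to at least $\operatorname{tr}M^2$.

The first lemma replaces a matrix by a banded one. It uses shifted grids as in [5]. The formula in part (d) is one step of oblivious amplitude amplification [2].

**Lemma 2.** *Let $V$ be a contraction between labeled spaces and let $s>0$.*

*(a) There is a matrix $V^{(s)}$ of bandwidth at most $12ds$ with $\|V^{(s)}\|_2\le2$. It is obtained by multiplying the entries of $V$ by numbers in $[0,1]$ that depend only on the labels and equal $1$ for lengths at most $s$.*

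*(b) If $f$ is a $1$-Lipschitz map from $\mathbb R^d$ to a Euclidean space, then $[f,V^{(s)}]$ has spectral norm $\lesssim_d s$, both as a block column and as a block row.*

*(c) If $V'$ is another contraction, then $\mu(VV';s)\lesssim_d\mu(V;s)+\mu(V';s)$.*

*(d) Suppose that $VV^*=I$ and $P=V^*V$. One can compute isometries $W$ and $\iota$ into a common labeled space such that*
$$\|WP-\iota V\|^2\le16\,T(V;s).$$
*Here $W$ has bandwidth at most $36ds$, and $\iota$ is a coordinate embedding that preserves labels. The new dimension is $4d$ times the sum of the two dimensions of $V$.*

*Proof.* For $a=1,\dots,4d$, take the grid of cubes of side $12ds$ with a vertex at $3sa(1,\dots,1)$. Each coordinate of a point $x$ is within $s$ of a grid hyperplane for at most one $a$. We can therefore select $d$ grids all of whose hyperplanes are farther than $s$ from $x$. Let $p_a(x)\in\{0,1\}$ indicate this selection.

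Let $V_a$ be the contraction obtained by deleting the entries of $V$ that join different cubes of grid $a$. Then $V^{(s)}=d^{-1}\sum_aV_ap_a$ satisfies (a). Subtracting a constant from $f$ on each cube proves (b).

For (c), let $V''$ retain the entries of $V'$ of length at most $s$. The product $V^{(s)}V''$ has bandwidth at most $13ds$, so
$$T(VV';13ds)\le2T(V;s)+8T(V';s).$$
Integrate over scales and use $\mu(\cdot\,;s)\le(13d)^{5/2}\mu(\cdot\,;13ds)$.

For (d), stack blocks over $a$ to form the isometries
$$W_0=\frac1{\sqrt d}\left(\begin{bmatrix}V_a\\(I-V_a^*V_a)^{1/2}\end{bmatrix}p_a\right)_a,\qquad \iota=\frac1{\sqrt{4d}}\left(\begin{bmatrix}I\\0\end{bmatrix}\right)_a .$$
With $S=V^{(s)}$ we have $\iota^*W_0=S/2$. Direct multiplication shows that
$$W=\iota S+W_0(I-S^*S)$$
is an isometry. Moreover,
$$WP-\iota V=\iota(S-V)P+W_0(V^*V-S^*S)P,$$
which has norm at most $4\|S-V\|$. A rotation among copies of the same site makes $\iota$ a coordinate embedding. ∎

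The next lemma rounds with a logarithmic loss. We will apply it only to a range of scales that is independent of $n$. Its random rotations are modeled on the conditioning of determinantal measures [15].

**Lemma 3.** *Let $z_\omega$, $\omega\in\Omega$, be distinct points of a Euclidean space, whose largest and smallest distances have ratio at most $r$, where $r\ge2$. Let $Z$ be the corresponding diagonal tuple and $Q$ a projector. One can compute a random orthonormal basis $(q_i)$ of the range of $Q$, and sites $\omega_i$, such that*
$$\mathbb E\sum_i\|(Z-z_{\omega_i})q_i\|^2\lesssim(\log r)^2\,\|[Z,Q]\|^2 .$$

*Proof.* Scale the smallest distance to $1$. Put $m=|\Omega|$ and $\mathcal E(Q)=\|[Z,Q]\|^2$, so that $\operatorname{off}(Q)\le\mathcal E(Q)$.

One step of the procedure chooses $\omega$ uniformly. Let $e=e_\omega$, $p=Q_{\omega\omega}$ and $\sigma=\sqrt{p(1-p)}$. If $\sigma=0$, do nothing. Otherwise $Qe=pe+\sigma u$ for a unit vector $u\perp e$. The plane spanned by $e$ and $u$ is invariant under $Q$, and there $Q$ projects onto $w=\sqrt p\,e+\sqrt{1-p}\,u$. Let $G$ be the rotation of this plane taking $w$ to $e$ with probability $p$, and to $u$ otherwise. Replace $Q$ by $Q'=GQG^*$.

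Given $\omega$, we have
$$Q'=Q-\sigma(eu^*+ue^*)+\xi(ee^*-uu^*),\qquad \mathbb E\xi=0,\quad\mathbb E\xi^2=\sigma^2 .$$
Put $b=(Z-z_\omega)u$, so that $\sum_\omega\sigma^2\|b\|^2=\mathcal E(Q)$. The second term deletes an off-diagonal row and column, and lowers $\mathcal E$ by $2\sigma^2\|b\|^2$. The third term raises its expectation by at most the same amount. Hence $\mathbb E\,\mathcal E(Q')\le\mathcal E(Q)$.

The diagonal entries keep their means, and the chosen one has variance $\sigma^2$. Since $\operatorname{off}(Q)=\sum_\omega Q_{\omega\omega}(1-Q_{\omega\omega})$, we also have
$$\mathbb E\operatorname{off}(Q')\le(1-1/m)\operatorname{off}(Q).$$

With $a=G^*u-u$,
$$D:=G^*ZG-Z=ba^*+ab^*+(u^*b)aa^* .$$
The two values of $G^*u$ are $-\sqrt{1-p}\,e+\sqrt p\,u$ and $w$. Given $\omega$, it follows that $\mathbb E|a|^2\le4\sigma^2$ and $\mathbb Ea=c_1e+c_2u$, with $|c_1|\le\sigma$ and $|c_2|\le2\sigma^2$. Thus $\mathbb E[D\mid\omega]$ is a sum of at most six terms of the form $ye^*$, $y(\sigma u)^*$, or their adjoints, with $\|y\|\lesssim\sigma\|b\|$. As $\omega$ varies, $e$ and $\sigma u$ run through the columns of the contractions $I$ and $\operatorname{offdiag}Q$. Therefore
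$$\|\mathbb ED\|\lesssim\mathcal E(Q)^{1/2}/m,\qquad \mathbb E\|D\|^2\lesssim\mathcal E(Q)/m .$$

Perform $\lceil2m\log r\rceil$ steps, and let $U$ be the product of the rotations. Then $U^*ZU-Z$ is a sum of increments $D$, each conjugated by the preceding rotations. Separating conditional means from martingale differences gives $\mathbb E\|[Z,U]\|^2\lesssim(\log r)^2\mathcal E(Q)$.

The final projector $\tilde Q=UQU^*$ satisfies $\mathbb E\operatorname{off}(\tilde Q)\le\mathcal E(Q)/r^2$. Let $\omega_i$ be the sites of its $\operatorname{rank}Q$ largest diagonal entries. By (F3) and (F2), its range has an orthonormal basis with $\sum_i|\tilde q_i-e_{\omega_i}|^2\le2\operatorname{off}(\tilde Q)$. Take $q_i=U^*\tilde q_i$ and use
$$(Z-z_{\omega_i})q_i=[Z,U^*]\tilde q_i+U^*(Z-z_{\omega_i})(\tilde q_i-e_{\omega_i}).\qquad∎$$

### 3.2 Sharpening a soft cut

Fix a projector $Q$ on a labeled space and a number $R\ge4$. Since the Gaussian kernel is positive definite, we can compute Euclidean points with
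$$|z_\omega|\le R,\qquad |z_\omega-z_{\omega'}|^2=R^2\big(1-e^{-|x_\omega-x_{\omega'}|^2/R^2}\big).\tag{3.1}$$
The last quantity lies between $\frac12\min(|x_\omega-x_{\omega'}|,R)^2$ and $\min(|x_\omega-x_{\omega'}|,R)^2$. Put $B=QZQ$ and $\beta=(I-Q)ZQ$. If $\Delta=Q\Delta Q$, then
$$[Z,\Delta]=[B,\Delta]+\beta\Delta-\Delta\beta^*,\tag{3.2}$$
and the three terms are orthogonal.

A *soft cut* is a matrix $M$ with $0\preceq M\preceq Q$. Its *window* $E(M)$ is its spectral projector for $(0,1)$. A soft cut $M'$ *refines* $M$ if $M'-M=E(M)(M'-M)E(M)$. In that case $E(M')\preceq E(M)$. A *test field* is a real diagonal tuple $\Phi$, of the same size as $Z$, with $|\Phi_\omega-\Phi_{\omega'}|\le|z_\omega-z_{\omega'}|$.

We call $(\nu,h)$ a *budget* for $M$ if
$$\operatorname{rank}E(M)\le\nu,\qquad\|[B,M]\|^2\le h,\qquad\|\beta E(M)\|^2\le h.\tag{3.3}$$
When $\mathbb F=\mathbb C$, we also require that every refinement $M'$ and every test field $\Phi$ satisfy
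$$|\operatorname{tr}(\Phi\cdot[B,M'])|\le h,\qquad\|[Q\Phi Q,M']\|\le\sqrt h+\|[B,M']\|.\tag{3.4}$$
The trace in (3.4) is the flux. Condition (3.4) and the last condition in (3.3) pass to refinements and to larger $h$.

**Lemma 4.** *There is $\kappa\in(0,\frac12]$ with the following property. From a soft cut with budget $(\nu,h)$, one can compute a refinement with a budget $(\nu',h')$ such that*
$$h'\le h/\kappa,\qquad\nu'h'\le(1-\kappa)\nu h .$$
*We have $\kappa\ge(2d)^{-C}$, and $\kappa$ is an absolute constant if $\mathbb F=\mathbb R$.*

*Proof.* We may assume that $\nu,h>0$. After rescaling $Z$, we may assume that $h=\nu$.

Let $\Lambda$ be a large absolute constant, to be fixed in Case 2. Put $\ell=256d\Lambda$ if $\mathbb F=\mathbb C$, and $\ell=1$ if $\mathbb F=\mathbb R$. Let $\tau$ be a sufficiently large absolute multiple of $\ell^2\Lambda^2$, and put $\zeta=\tau^{-5}/2$.

Write $E=E(M)$ and $v=[B,M]$. The components of $v$ are skew-Hermitian. Indices $i,j$ refer to an eigenbasis of $M$ on the range of $Q$, with eigenvalues $\lambda_i$. The *ramp* across an interval is the continuous function that is $0$ to its left, $1$ to its right, and affine on it.

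*A sufficient condition.* Suppose we can sample a Hermitian matrix $\hat M$ with $\hat M-M=E(\hat M-M)E$, and a tuple $Y$, such that
$$\mathbb E\|[B,\hat M]-[\hat M,Y]\|^2\le(1-\zeta)\nu,\qquad\mathbb E\|Y\|^2\le\nu/\zeta^2.\tag{3.5}$$
Put $t=\lceil16\zeta^{-4}\rceil$, and let $f_a$ be the ramp across $[a/t,(a+1)/t]$ for $0\le a<t$. Each $f_a(\hat M)$ refines $M$, and the ranks of their windows sum to at most $\nu$. We have
$$\sum_a|f_a(\lambda)-f_a(\lambda')|^2\le\min(t^2|\lambda-\lambda'|^2,\,t).$$
Working in an eigenbasis of $\hat M$, we obtain
$$\frac1t\Big(\sum_a\|[B,f_a(\hat M)]\|^2\Big)^{1/2}\le\|[B,\hat M]-[\hat M,Y]\|+\frac{\|Y\|}{\sqrt t}.$$
The square of the right side has mean at most $(1-\zeta/4)\nu$. It is therefore at most $(1-\zeta/8)\nu$ with probability at least $\zeta/8$, and we resample until this happens.

By averaging, some $f_a(\hat M)$ has window rank $p\nu/t$ and squared commutator norm $qt\nu$, with $p+q\le2-\zeta/8$. It has the budget $(p\nu/t,\ \max(q,\frac12)t\nu)$, and $p\max(q,\frac12)\le1-\zeta/16$. This proves the lemma with $\kappa=1/(2t)$ whenever (3.5) is available.

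*Case 1: the entries $v_{ij}$ with $|\lambda_i-\lambda_j|>\zeta$ have squared norm at least $\zeta\nu$.* Take $\hat M=M$. Put $Y_{ij}=v_{ij}/(\lambda_i-\lambda_j)$ on these entries, and $Y_{ij}=0$ elsewhere. Then (3.5) holds.

Assume from now on that Case 1 fails. Partition the line into half-open intervals $\mathcal I$ of length $1/\tau$. Let $E_{\mathcal I}$ be the corresponding spectral projectors of $M$, and put $\mathcal P(S)=\sum_{\mathcal I}E_{\mathcal I}SE_{\mathcal I}$. Averaging over shifts shows that the best shift of the partition satisfies
$$\|v-\mathcal Pv\|^2\le(1+\tau)\zeta\nu\le\nu/\tau^4 .$$
Call $\mathcal I$ *good* if $\mathcal I\subset[\frac13,\frac23]$ and $\operatorname{rank}E_{\mathcal I}\le8\nu/\tau$. There are at least $\tau/8$ and at most $\tau/3$ good intervals.

Let $\psi$ be the ramp across $[\frac13,\frac23]$. Let $\varphi$ be the matrix obtained by applying $\min(1,3\lambda,3-3\lambda)$ to $M$. Let $M_{\mathcal I}$ be obtained by applying the ramp across $\mathcal I$ to $M$. For good $\mathcal I$,
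$$\|[B,M_{\mathcal I}]-\tau E_{\mathcal I}vE_{\mathcal I}\|\le\sqrt\nu/\tau,\qquad\|[B,M_{\mathcal I}]-\tau E_{\mathcal I}v\varphi\|\le\sqrt\nu/\tau.\tag{3.6}$$
Indeed, both differences are dominated entrywise by $\tau(v-\mathcal Pv)$ in absolute value.

*Case 2: some good interval has $\|E_{\mathcal I}vE_{\mathcal I}\|_*\le\nu/(\Lambda\tau)$.* Put $\Delta=M_{\mathcal I}-\psi(M)$, so that $\Delta=\varphi\Delta\varphi$ and $\|\Delta\|_2\le1$. By (3.2), (3.6) and (F1),
$$[Z,\Delta]=S_1+S_2,\qquad\|S_1\|\le6\sqrt\nu,\qquad\|S_2\|_*\le\nu/\Lambda .$$
For a standard Gaussian vector $\xi$, let $\Delta_\xi=e^{\mathrm i\xi\cdot Z/\Lambda}\Delta e^{-\mathrm i\xi\cdot Z/\Lambda}$. Integrating the derivative writes $\Delta_\xi-\Delta$ as a sum of two terms. One has Frobenius norm at most $\|\xi\cdot S_1\|/\Lambda$, and the other has nuclear norm at most $\|\xi\cdot S_2\|_*/\Lambda$. Pair this decomposition with $\Delta_\xi-\Delta$, which has spectral norm at most $2$, to get
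$$\|\Delta_\xi-\Delta\|^2\le\|\xi\cdot S_1\|^2/\Lambda^2+4\|\xi\cdot S_2\|_*/\Lambda .$$
Concavity of the trace of the square root gives $\mathbb E\|\xi\cdot S_2\|_*\le\|S_2\|_*$. With $u_{\omega\omega'}=|z_\omega-z_{\omega'}|^2/(2\Lambda^2)$, it follows that
$$\sum_{\omega,\omega'}(1-e^{-u_{\omega\omega'}})|\Delta_{\omega\omega'}|^2\le20\nu/\Lambda^2 .$$
The contraction $\tilde\Delta=\mathbb E\Delta_\xi$ has entries $e^{-u_{\omega\omega'}}\Delta_{\omega\omega'}$. Hence $\|\tilde\Delta-\Delta\|^2\lesssim\nu/\Lambda^2$. Since $ue^{-2u}\le1-e^{-u}$, we also have $\|[Z,\tilde\Delta]\|^2\lesssim\nu$.

Put $\hat M=\psi(M)+\varphi\tilde\Delta\varphi$ and $M'=\psi(\hat M)$. Then $M'$ refines $M$, and $\|\hat M-M_{\mathcal I}\|^2\lesssim\nu/\Lambda^2$. All but at most $8\nu/\tau$ eigenvalues of $M_{\mathcal I}$ are $0$ or $1$. The Hoffman–Wielandt inequality therefore gives $\operatorname{rank}E(M')\lesssim\nu/\Lambda^2$. The product rule, (F1) and the identity
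$$\varphi[B,\tilde\Delta]\varphi=\varphi[Z,\tilde\Delta]\varphi-\varphi\beta^*\tilde\Delta\varphi+\varphi\tilde\Delta\beta\varphi$$
give $\|[B,M']\|^2\lesssim\nu$. Thus $(C\nu/\Lambda^2,C\nu)$ is a budget for $M'$, with $C\ge1$ independent of $\Lambda$. Fix $\Lambda$ with $\Lambda^2\ge2C^2$ to finish this case.

*Case 3: neither of the previous cases holds.* Then
$$\sum_{\mathcal I\text{ good}}\|E_{\mathcal I}vE_{\mathcal I}\|_*\ge\nu/(8\Lambda).\tag{3.7}$$
We will obtain (3.5) from a local random perturbation of $M$. Choose nonnegative diagonal matrices $g_c$ with $\sum_cg_c^2=I$, each supported on a set of $z$-diameter at most $\ell$. If $\mathbb F=\mathbb R$, use the indicators of single sites. If $\mathbb F=\mathbb C$, require that
$$\sum_c|g_c^2(\omega)-g_c^2(\omega')|\le(8d/\ell)\,|z_\omega-z_{\omega'}|.\tag{3.8}$$
For the metric (3.1), such a partition exists for every $\ell>0$. Use the single function $1$ if $\ell\ge R$. Otherwise let the $g_c^2$ be tensor products of hat functions of mesh $\ell/(2\sqrt d)$. Since all $\ell$ are allowed, the rescaling of $Z$ is harmless.

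Put $w_c=\varphi g_c$ and $m_c=\|w_c\|^2$, omitting those $c$ with $m_c=0$. Then $\sum_cw_cw_c^*=\varphi^2$ and $\sum_cm_c\le\nu$. Let $H_c$ be independent GUE matrices on the supports of the $g_c$, normalized by $\mathbb EH_cSH_c=(\operatorname{tr}S)I$. In the real case they are real scalars. Define
$$G=\sum_cm_c^{-1/2}w_cH_cw_c^*,\qquad\hat M=M+G/\tau,\qquad Y_0=\mathcal P[G,v],\qquad y^2=\mathbb E\|Y_0\|^2 .$$
We have $\mathbb EG^2=\varphi^2\preceq I$, so $y^2\le4\nu$. Let $z_c$ be the value of $z$ at a site in the support of $g_c$. Then
$$(B-z_c)w_c=[B,\varphi]g_c-\varphi\beta^*g_c+\varphi(Z-z_c)g_c,$$
and consequently
$$\gamma^2:=\mathbb E\|[B,G]\|^2\le4\sum_c\|(B-z_c)w_c\|^2\lesssim\ell^2\nu.\tag{3.9}$$

We next bound $y$ from below. Put
$$p_{c\mathcal I}=\|E_{\mathcal I}w_c\|\,\|E_{\mathcal I}vw_c\|,\qquad f_{c\mathcal I}=\big(\operatorname{Im}\operatorname{tr}(w_c^*E_{\mathcal I}v_kw_c)\big)_k,$$
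so that $|f_{c\mathcal I}|\le p_{c\mathcal I}$. The GUE covariance gives
$$\mathbb E\|aHb^*+bHa^*\|^2=2\|a\|^2\|b\|^2+2\operatorname{Re}\big((\operatorname{tr}a^*b)^2\big).$$
Apply this with $a=E_{\mathcal I}w_c$ and $b=E_{\mathcal I}v_kw_c$. Since $v_k$ is skew-Hermitian, we get
$$y^2\ge2\sum_{c,\mathcal I}\frac{p_{c\mathcal I}^2-|f_{c\mathcal I}|^2}{m_c}\ge2\sum_{c,\mathcal I}\frac{(p_{c\mathcal I}-|f_{c\mathcal I}|)^2}{m_c}.\tag{3.10}$$
For good $\mathcal I$, choose a tuple $u=E_{\mathcal I}uE_{\mathcal I}$ with $\|u\|_2\le1$ and $\langle u,v\rangle=\|E_{\mathcal I}vE_{\mathcal I}\|_*$. Since $u\varphi^2=u$,
$$\|E_{\mathcal I}vE_{\mathcal I}\|_*=\sum_c\langle uE_{\mathcal I}w_c,E_{\mathcal I}vw_c\rangle\le\sum_cp_{c\mathcal I}.\tag{3.11}$$

We claim that
$$\sum_{\mathcal I\text{ good}}\sum_c|f_{c\mathcal I}|\le\nu/(16\Lambda).\tag{3.12}$$
In the real case the left side is zero. In the complex case, fix a good $\mathcal I$ and put $\Phi=\sum_cg_c^2f_{c\mathcal I}/|f_{c\mathcal I}|$, omitting zero terms. Then $|\Phi_\omega|\le1$. By (3.8), $\Phi/\lambda$ is a test field for $\lambda=1/(32\Lambda)$. With $D=[B,M_{\mathcal I}]-\tau E_{\mathcal I}v\varphi$, condition (3.4) gives
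$$\tau\sum_c|f_{c\mathcal I}|=\tau\operatorname{Im}\operatorname{tr}(\Phi\cdot E_{\mathcal I}v\varphi)\le\lambda\nu+|\operatorname{tr}(\Phi\cdot D)| .$$
Split $D=ED+(Q-E)DE+(Q-E)D(Q-E)$. By (3.6) and $\|\Phi E\|\le\sqrt\nu$, the first two terms contribute at most $2\nu/\tau$ to the trace.

The third term equals $(Q-E)v(Q-E)$, and it only joins the eigenspaces of $M$ for $0$ and $1$. On these two blocks, $Q\Phi Q$ agrees up to sign with $[Q\Phi Q,M]$. By (3.4), this term contributes at most $2\lambda\nu$. Summing over the at most $\tau/3$ good intervals bounds the left side of (3.12) by $(\lambda+1/\tau)\nu$, which proves the claim.

Combining (3.7) and (3.10)–(3.12) with the Cauchy–Schwarz inequality gives $\nu/(16\Lambda)\le y\sqrt{\tau\nu}$. That is,
$$y^2\ge\nu/(256\Lambda^2\tau).\tag{3.13}$$
By (3.9) and the choice of $\tau$, this implies $\gamma^2/\tau^2\le y^2/104$.

Write $G=\sum_a\xi_aG_a$ and $Y_0=\sum_a\xi_aY_a$ with independent real standard Gaussians $\xi_a$. Since $\sum_aG_a^2\preceq I$, Wick's formula gives
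$$\mathbb E\|GY_0\|^2=\Big\|\sum_aG_aY_a\Big\|^2+\sum_{a,b}\|G_aY_b\|^2+\sum_{a,b}\langle G_aY_b,G_bY_a\rangle\le3y^2 .$$
Also $\|[M,Y_0]\|\le\|Y_0\|/\tau$ and $\langle v,[G,Y_0]\rangle=\langle[G,v],Y_0\rangle=\|Y_0\|^2$. Odd moments vanish, so
$$\mathbb E\|[B,\hat M]\|^2\le\nu+\frac{\gamma^2}{\tau^2},\qquad\mathbb E\|[\hat M,Y_0]\|^2\le\frac{13y^2}{\tau^2},$$
$$\mathbb E\operatorname{Re}\langle[B,\hat M],[\hat M,Y_0]\rangle\ge\frac{y^2}\tau-\frac{\gamma y}{\tau^2}\ge\frac{y^2}{2\tau}.$$
For $Y=\tau Y_0/26$, these estimates yield
$$\mathbb E\|[B,\hat M]-[\hat M,Y]\|^2\le\nu+\gamma^2/\tau^2-y^2/52\le\nu-y^2/104 .$$
Together with (3.13) and $y^2\le4\nu$, this proves (3.5). ∎

Put $\alpha=\kappa/(4\log(1/\kappa))$, so that $0<\alpha<\frac12$.

**Corollary 5.** *If $M$ has budget $(h,h)$, one can compute a projector $\Pi$ that refines $M$ and satisfies*
$$\|[B,\Pi]\|^2\lesssim R^{1-\alpha}h .$$
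*The value of $h$ need not be known.*

*Proof.* Apply Lemma 4 successively $\lfloor\log R/(2\log(1/\kappa))\rfloor$ times. The result $M'$ has a budget with $h'\le\sqrt R\,h$ and $\sqrt{\nu'h'}\lesssim R^{-\alpha}h$. Let $\Pi$ be the spectral projector of $M'$ above a uniform threshold in $(0,1)$. In an eigenbasis of $M'$,
$$\mathbb E\|[B,\Pi]\|^2=\sum_{i,j}|B_{ij}|^2|\lambda_i-\lambda_j|\le h'+R\sqrt{2\nu'h'} .$$
Here the pairs outside the window contribute at most $h'$. For the other pairs we used Cauchy–Schwarz and $\|BE(M')\|^2\le R^2\nu'$. Choose the best threshold.

Now suppose that $h$ is unknown. If $M$ is a projector, return it. Otherwise start with the smallest $h$ allowed by (3.3) with $\nu=h$, which is at least $1$. Condition (3.4) was used only to prove (3.13), and $y^2$ can be computed explicitly. Whenever (3.13) fails in Case 3, double the initial $h$ and restart. The final value is at most twice any valid one. Since $h=CR^2|\Omega|$ is always valid, there are $O(\log(R|\Omega|))$ restarts. ∎

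### 3.3 Bound on the flux

The next lemma derives small flux from the existence of a localized basis. The algorithm never has to find that basis.

**Lemma 6.** *Let $\operatorname{off}(Q)\le N$, and let $U$ be a labeled basis of $Q$ with $T(U;1)\le F$. Let $f,g$ be $1$-Lipschitz maps from $\mathbb R^d$ to the same Euclidean space, both bounded by $R$. Let $D:\mathbb R^d\to\mathbb R$ be $1$-Lipschitz for the $\ell^\infty$ norm. Put $\tilde\chi=\min(1,\max(0,D))$ and $\mathcal N=\{|D|\le100d\}$. Then*
$$\big|\operatorname{tr}\big(f\cdot[QgQ,Q\tilde\chi Q]\big)\big|\lesssim_dR^2\big(\sqrt{NF}+F\big)+\mu(1_{\mathcal N}U;1).$$

*Proof.* For a matrix $V$ of the same shape as $U$, define
$$f^V=f+V^*[f,V],\qquad c(V)=\operatorname{tr}\big(f^V\cdot[g^V,\tilde\chi^V]\big).$$
Since $f^U=U^*fU$, we must bound $c(U)$. The trace $\operatorname{tr}(a[b,c])$ is invariant under cyclic permutations of its three arguments.

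*Truncation.* Replacing $U$ by $U^{(1)}$ changes $f^U$ and $g^U$ by $O(R\sqrt F)$ in Frobenius norm, and $\tilde\chi^U$ by $O(\sqrt F)$. Their spectral norms, as block rows or columns, remain $O(R)$ and $O(1)$, respectively. For diagonal $a,b$ we have
$$[QaQ,QbQ]=Q\big(a\operatorname{offdiag}(Q)\,b-b\operatorname{offdiag}(Q)\,a\big)Q .$$
Hence $[f^U,\tilde\chi^U]$ and $[g^U,\tilde\chi^U]$ have norm $O(R\sqrt N)$, and $\sum_k[f_k^U,g_k^U]$ has norm $O(R^2\sqrt N)$. Replacing the three arguments one at a time gives
$$|c(U)-c(U^{(1)})|\lesssim R^2(\sqrt{NF}+F).$$

*Localization.* Put $V=1_{\mathcal N}U$, so that $V^{(1)}=1_{\mathcal N}U^{(1)}$. Expand $c(U^{(1)})$ and $c(V^{(1)})$ as sums over triples of indices, and group the terms by their underlying set of indices. Only sets of diameter at most $24d$ contribute. Each group depends only on the rows within distance $12d$ of its set.

If all these rows lie in $\mathcal N$, the two groups agree. Otherwise $\tilde\chi$ is constant on the set and on these rows. The third argument is then a multiple of the identity on the set, and the terms in each group cancel. Thus $c(U^{(1)})=c(V^{(1)})$.

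*Dyadic expansion.* Put $V_i=V^{(2^{-i})}$ and $\partial_if=f^{V_i}-f^{V_{i+1}}$. For large $i$ we have $f^{V_i}=f$, so $f^{V_0}=f+\sum_{i\ge0}\partial_if$. Moreover,
$$\partial_if=(V_i-V_{i+1})^*[f,V_i]+V_{i+1}^*[f,V_i-V_{i+1}].$$
By Lemma 2, $\partial_if$ has bandwidth $\lesssim_d2^{-i}$, row and column spectral norms $\lesssim_d2^{-i}$, and Frobenius norm
$$\|\partial_if\|\lesssim_de_i:=2^{-i}\,T(V;2^{-i-1})^{1/2}.$$
The same bounds hold for $g$ and $\tilde\chi$.

Insert these expansions into $c(V_0)$. Terms with at least two diagonal arguments vanish. In a term with one diagonal argument, move the commutator onto that argument and the factor of larger index. This gives a bound $\lesssim_d2^{-\max(i,j)}e_ie_j$. In a term with no diagonal argument, estimate the factor of largest index in the spectral norm and the other two in the Frobenius norm. Summing over the largest index gives the same bound. Therefore
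$$|c(V_0)|\lesssim_d\Big(\sum_i2^{-i/2}e_i\Big)^2\lesssim\sum_i2^{-5i/2}\,T(V;2^{-i-1})\lesssim\mu(V;1).\qquad∎$$

### 3.4 Bound at one scale

When the length scale grows by a factor $K$, the cost of a misplaced vector grows by $K^2$. The following theorem reduces the misplaced mass by more than that.

**Theorem 7.** *For every $\eta\in(0,\frac12]$ there is $K$, with $\eta^{-2}\le K\le(2d/\eta)^{C/\alpha}$, for which the following holds. Suppose that a projector $Q$ has a labeled basis $U_\star$, and that*
$$\operatorname{off}(Q)\le N,\quad\mu(U_\star;1)\le N,\quad T(Q;1)\le F,\quad T(U_\star;1)\le F .$$
*Put $S=N+K^6F$. Without knowing $U_\star$, $N$ or $F$, one can compute a random labeled basis $U=(q_i)$ of $Q$, in which $q_i$ carries the label of a site $\omega_i$, such that*
$$\mathbb E\,\mu(U;K)\le\eta K^{-2}S,\qquad\mathbb E\sum_i\big(1-|q_i(\omega_i)|^2\big)\le K^2S .$$

*Proof.* Let $R$ be large, and put $\theta=R^{-\alpha/3}$ and $K=R\theta^{-2/5}$. Use the notation of Section 3.2. Note that $\|[Z,Q]\|^2\le dN+R^2F\lesssim_dS$.

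Choose a uniformly shifted grid of cubes of side $R$. Let $D(x)$ be the distance from $x$ to the grid hyperplanes, minus $\theta R$. Let $\chi$ be the indicator of $\{D>0\}$, let $\mathcal B=\{|D|\le1\}$, and define $\tilde\chi$ and $\mathcal N$ as in Lemma 6. Each site lies in $\mathcal N\supset\mathcal B$ with probability $\lesssim_d1/R$. It has $\chi=0$ with probability at most $2d\theta$.

*Step 1: a soft cut with a small budget.* All nonzero entries of $[\chi,Q]$ in rows outside $\mathcal B$ have length greater than $1$. Their squared norm is therefore at most $F$. Hence
$$h_0:=\|[\chi,Q]\|^2+\|[Z,Q]1_{\mathcal B}\|^2+R^2F$$
has mean $\lesssim_dS/R$.

Put $\Gamma=(I-Q)\chi Q$. For a test field $\Phi$, put $\beta_\Phi=(I-Q)\Phi Q$. Subtracting a constant, we may assume that $|\Phi_\omega|\le R$. Inserting $1_{\mathcal B}+1_{\mathcal B^c}$ between the two commutators gives
$$\|\beta_\Phi^*\Gamma\|^2+\|\beta_\Phi\Gamma^*\|^2=\|[\Phi,Q][\chi,Q]\|^2\lesssim h_0.\tag{3.14}$$
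This applies in particular to $\Phi=Z$.

Let $M_0=Q\chi Q$, $\Xi=M_0-M_0^2=\Gamma^*\Gamma$, and $M=\psi(M_0)$, where $\psi$ is again the ramp across $[\frac13,\frac23]$. We have $E(M)\preceq5\Xi$ and $[Q\Phi Q,M_0]=\Gamma^*\beta_\Phi-\beta_\Phi^*\Gamma$. By (3.14) and (F1), condition (3.3) holds with $\nu=h=Ch_0$.

Let $M'$ be any refinement of $M$. Considering $E(M)$ and its complement separately shows that
$$\Delta:=M'-M_0=\Xi^{1/2}\Delta'\,\Xi^{1/2},\qquad\|\Delta'\|_2\le5.\tag{3.15}$$
By (3.2) and (3.14),
$$\|[Q\Phi Q,\Delta]\|\le\|[\Phi,\Delta]\|\le\|[Z,\Delta]\|\le\|[B,M']\|+C\sqrt{h_0}.\tag{3.16}$$
Together with the formula for $[Q\Phi Q,M_0]$, this proves the second inequality in (3.4) with $h=Ch_0$.

For the flux, note that every $Y=QYQ$ satisfies
$$\operatorname{tr}(\Phi\cdot[B,Y])=\operatorname{tr}\big((\beta^*\cdot\beta_\Phi-\beta_\Phi^*\cdot\beta)Y\big).$$
We split $M'=\Delta+Q(\chi-\tilde\chi)Q+Q\tilde\chi Q$.

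- The flux of $\Delta$ is $O(h_0)$, by (3.14) and (3.15).
- The flux of $Q(\chi-\tilde\chi)Q$ is at most $2\|\beta1_{\mathcal B}\|\|\beta_\Phi1_{\mathcal B}\|\le2h_0$ in absolute value, because $\beta_\Phi=(I-Q)[\Phi,Q]$.
- Lemma 6 bounds the flux of $Q\tilde\chi Q$. Indeed, $\Phi$ and $z$ are $1$-Lipschitz functions of the labels. Kirszbraun's theorem, followed by projection onto a ball, extends them to $\mathbb R^d$ with the same Lipschitz constant and bound.

Thus $M$ has a budget $(h,h)$ with
$$h\lesssim_dh_0+R^2(\sqrt{NF}+F)+\mu(1_{\mathcal N}U_\star;1),\qquad\mathbb Eh\lesssim_dS/R .$$
Corollary 5 gives a projector $\Pi$. From now on, let $\Delta=\Pi-M_0$. By (3.16),
$$\mathbb E\|[B,\Pi]\|^2+\mathbb E\|[Z,\Delta]\|^2\lesssim_d\theta^3S.\tag{3.17}$$

*Step 2: the remainder has a small commutator.* Since $\Pi$ refines $M$, we have $Q-\Pi\preceq3Q(I-\chi)Q$. By (3.2) and (3.17),
$$\mathbb E\|[Z,Q-\Pi]\|^2\le\mathbb E\|[B,\Pi]\|^2+6\,\mathbb E\|\beta(I-\chi)\|^2\lesssim_d\theta S.\tag{3.18}$$
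Also $\operatorname{off}(M_0)\le4N$ and $\|\Delta\|^2\lesssim\operatorname{tr}\Xi\le N$. Hence $\operatorname{off}(\Pi)+\operatorname{off}(Q-\Pi)\lesssim N$.

*Step 3: $\Pi$ is nearly block diagonal.* Let $b$ be the squared norm of the entries of $\Pi$ that join different cubes. The contraction $Q\chi$ is within $\sqrt F$ of its block diagonal part. Therefore $M_0=(Q\chi)(Q\chi)^*$ is within $2\sqrt F$ of a block diagonal matrix.

Let $\mathcal W=\{D\le-\theta R/2\}$. By (3.15) and $\Xi\preceq M_0$,
$$\|1_{\mathcal W}\Delta\|^2\le25\|1_{\mathcal W}Q\chi\|^2\le25F .$$
Two sites outside $\mathcal W$ in different cubes have distance greater than $\theta R$. Together with (3.17), this gives
$$\mathbb Eb\lesssim F+\frac{\mathbb E\|[Z,\Delta]\|^2}{\theta^2R^2}\lesssim_d\frac{\theta S}{R^2}.$$
Diagonalize the block diagonal part of $\Pi$ block by block. Let $\Pi'$ project onto the eigenvectors for its $\operatorname{rank}\Pi$ largest eigenvalues. Then $\Pi'$ is block diagonal, and (F3) gives $\|\Pi-\Pi'\|^2\le2b$.

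*Step 4: choosing the basis.* Put $\tilde z_\omega=(z_\omega,\sqrt{\theta/2}\,e_\omega)$. The distances between these points lie in $[\sqrt\theta,2R]$. Steps 2 and 3 give
$$\mathbb E\|[\tilde Z,Q-\Pi]\|^2\lesssim_d\theta S,\qquad\mathbb E\|[\tilde Z,\Pi']\|^2\lesssim_dS .$$
Apply Lemma 3 to $Q-\Pi$, and separately to each block of $\Pi'$. The resulting basis of $\Pi'$ has bandwidth at most $R$. Use (F2) to replace it by a basis of $\Pi$ at squared distance at most $4b$, keeping the sites $\omega_i$. Together with the basis of $Q-\Pi$, this gives a labeled basis $U$ of $Q$.

With $\sigma=\sum_i\|(\tilde Z-\tilde z_{\omega_i})q_i\|^2$, we have
$$\mathbb E\sigma\lesssim_dS\log^2R,\qquad\mathbb E\,T(U;R)\lesssim_d\theta R^{-2}S\log^2R .$$
Splitting the entries of $U$ at length $R$ yields
$$\mathbb E\,\mu(U;K)\le2K^{-5/2}R^{1/2}\,\mathbb E\sigma+\mathbb E\,T(U;R)\lesssim_d\theta^{1/5}(\log R)^2K^{-2}S .$$
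Moreover, $\sum_i(1-|q_i(\omega_i)|^2)\le\sigma/\theta$. Since $\log^2R\lesssim\alpha^{-2}R^{\alpha/30}$ and $1/\alpha\lesssim_d1$, the choice $R=(2d/\eta)^{C/\alpha}$ with $C$ large proves all assertions. ∎

### 3.5 Bound over all scales

**Theorem 8.** *Let $A$ be any family of $d$ Hermitian $n\times n$ matrices, and let $\epsilon$ be its distance from the commuting Hermitian families. For every $\delta>0$, Algorithm 1 returns a unitary matrix $U$ with*
$$\big(\mathbb E\operatorname{err}(U)^2\big)^{1/2}\le C_d(\epsilon+\delta),\qquad C_d=\exp\big((2d)^C\big).$$
*The expected number of operations is at most $2^d$ times a polynomial in $n$, $d$ and $\log(2+\|A\|/\delta)$. For $\mathbb F=\mathbb R$, the output is orthogonal, one can take $C_d=(2d)^C$, and the factor $2^d$ is absent.*

*Proof.* Put $V_\star=JJ_\star^*$ and
$$N_j=\mu(J_jJ^*;s_j),\qquad F_j=T(P;s_j)+\mu(V_\star;s_j),\qquad D_j=T(J_{j+1}J_j^*;0).$$
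The scales grow geometrically, so $\sum_js_j^2\min(1,\ell/s_j)^{5/2}\lesssim\ell^2$ for every $\ell\ge0$. By (1.1),
$$\sum_js_j^2F_j\lesssim\|[X,P]\|^2+\|[X,V_\star]\|^2\lesssim(\varrho+\epsilon)^2.\tag{3.19}$$

Consider step $j$, conditionally on the preceding steps. Write $V=J_jJ^*$, $Q=WPW^*$ and $s'=100ds_j$. Lemma 2(d) gives $\|WP-\iota V\|^2\le16N_j$. Hence
$$\operatorname{off}(Q)\le\|Q-\iota\iota^*\|^2\le64N_j,\qquad\mu(WP;s_j)\le34N_j .$$
The matrix $U_\star=WV_\star=(WP)V_\star$ is a labeled basis of $Q$. By Lemma 2(c), $\mu(U_\star;s')\lesssim_dN_j+F_j$. Since $W$ is an isometry of bandwidth at most $36ds_j$, each of $T(Q;s')$, $T(U_\star;s')$ and $T(WP;s')$ is at most $F_j$. Thus Theorem 7 applies, in units of $s'$, with $N\lesssim_dN_j+F_j$ and $F=F_j$.

Let $U$ be the basis it produces. Then $J_{j+1}J^*=U^*WP$ and $s_{j+1}=Ks'$. We have
$$\mu(WP;Ks')\le K^{-5/2}\mu(WP;s')+T(WP;s')\le34\eta K^{-2}N_j+F_j .$$
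Lemma 2(c) and Theorem 7 now give
$$\mathbb EN_{j+1}\lesssim_d\eta K^{-2}\,\mathbb EN_j+K^4F_j .$$
Fix $\eta=(2d)^{-C}$ with $C$ sufficiently large. This also fixes $K\ge2d$, and we obtain
$$s_{j+1}^2\,\mathbb EN_{j+1}\le\tfrac12s_j^2\,\mathbb EN_j+K^Cs_j^2F_j.\tag{3.20}$$

Next, $J_{j+1}J_j^*=U^*WPV^*$ is within $4\sqrt{N_j}$ of $U^*\iota$. The entries of $U^*\iota$ of positive length have squared norm at most $\sum_i(1-|q_i(\omega_i)|^2)$. The second bound of Theorem 7 therefore gives $\mathbb ED_j\le K^C(\mathbb EN_j+F_j)$. Since $s_0^2N_0\le s_0^2n=\varrho^2$, summing (3.20) and using (3.19) yields
$$\sum_{j<L}s_j^2\,\mathbb E(N_j+D_j)\le K^C(\varrho+\epsilon)^2.\tag{3.21}$$

It remains to check that later steps preserve what was achieved at smaller scales. Write
$$J_LJ^*=(J_LJ_{L-1}^*)\cdots(J_{j+1}J_j^*)(J_jJ^*).$$
Replace every factor except the last by its part of bandwidth zero, which is a contraction. This shows that
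$$T(J_LJ^*;s_j)^{1/2}\le N_j^{1/2}+\sum_{j\le i<L}D_i^{1/2}.$$
By Cauchy–Schwarz, the square of the last sum is $\lesssim\sum_{j\le i<L}(s_i/s_j)D_i$. No entry of $J_LJ^*$ has length greater than $s_L$. Summing geometric series and using (3.21), we conclude that
$$\mathbb E\|[X,J_LJ^*]\|^2\le d\Big(ns_0^2+\sum_{j<L}s_{j+1}^2\,\mathbb E\,T(J_LJ^*;s_j)\Big)\le K^C(\varrho+\epsilon)^2 .$$
By (1.1), $\operatorname{err}(J_L^*)\le\varrho+\|[X,J_LJ^*]\|$, and Lemma 1 gives $\varrho\le3d\epsilon+2\delta$. The error bound follows with $C_d=(2d)^{C/\alpha}$. By Lemma 4, $1/\alpha\le(2d)^C$, and $\alpha$ is absolute in the real case.

Finally, there are $L\lesssim\log(2+\sqrt n\,\|A\|/\delta)$ steps. Each starts from the original frame $J$ and works in dimension $O(dn^2)$. The quantities $\log R$ and $1/\kappa$ are polynomial in $d$. The best shift in Lemma 4 and the best threshold in Corollary 5 can be found among polynomially many candidates determined by the eigenvalues. The only further cost comes from the partition (3.8), in which a site belongs to at most $2^d$ supports. ∎

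By Markov's inequality, the best of $m$ independent runs has error at most $2C_d(\epsilon+\delta)$ with probability at least $1-4^{-m}$.

The additive tolerance can be removed. Comparing $A$ with its diagonal part in an optimal basis gives $\|[A_k,A_l]\|\le4\|A\|\epsilon$. A commuting family can be diagonalized exactly. For any other family, we may choose
$$\delta=\max_{k,l}\frac{\|[A_k,A_l]\|}{4\|A\|}\le\epsilon.\tag{3.22}$$
For rational input, $\log(\|A\|/\delta)$ is then polynomial in the input length.

**Corollary 9.** *There is an absolute constant $C$ with the following property. Given a nonnormal $M\in\mathbb C^{n\times n}$, one can compute a normal matrix $N$ such that, with probability at least $3/4$,*
$$\|M-N\|_F\le C\min_{N'\text{ normal}}\|M-N'\|_F .$$
*The expected number of operations is polynomial in $n$ and $\log\big(2+\|M\|_F^2/\|M^*M-MM^*\|_F\big)$.*

*Proof.* Write $M=A_1+\mathrm iA_2$ with $A_1,A_2$ Hermitian. For a unitary $U$, the nearest matrix to $M$ that $U$ diagonalizes is $N=U\operatorname{diag}(U^*MU)U^*$, and $\|M-N\|_F=\operatorname{err}(U)$. Thus $\epsilon$ is the distance from $M$ to the normal matrices. Apply Theorem 8 with $d=2$ and the tolerance (3.22). ∎

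## 4 Conclusion

For any fixed number of Hermitian matrices, the global optimum of JD can be approximated in polynomial time within a constant factor. This includes the nearest normal matrix problem. The magnification of the input error therefore need not grow with the size of the matrices.

The result is theoretical. Its constants are very large, the algorithm has not been implemented, and we have not analyzed finite-precision arithmetic. It remains open whether the factor can be made independent of $d$, and whether a method as cheap as that of [9] admits a guarantee independent of $n$.
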